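\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Fisher--Hartwig asymptotics to all orders for random normal matrices with arbitrary analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

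\begin{abstract}
We study $\mathbb{E}[\prod_j\omega(z_j)]$, where the $z_j$ are the eigenvalues of a random normal matrix with a general potential, or the points of the corresponding determinantal process on a compact K\"ahler manifold of any dimension. The weight $\omega$ has root-type singularities on arbitrary real-analytic sets and jumps across arbitrary subanalytic sets in the bulk. These sets may have corners, crossings, cusps and tangencies, and may merge as $n\to+\infty$. We prove that the logarithm of this expectation has a complete asymptotic expansion in powers of $n$ and $\ln n$. For fixed $\omega$ we compute the surface term, and in the plane we find the Fisher--Hartwig exponent of a point where several singular curves meet. We also show that powers such as $n^{1/4}$ and $n^{1/3}$ occur.
\end{abstract}

\section{Introduction and statement of results}

The eigenvalues of a random normal matrix with potential $Q$ are distributed according to
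\begin{equation}\label{law}
\frac{1}{n!Z_n}\prod_{j<k}|z_k-z_j|^2\prod_{j=1}^n e^{-nQ(z_j)}dV(z_j),\qquad z_1,\dots,z_n\in\C,
\end{equation}
where usually $dV=d^2z$. This paper is about the large $n$ behavior of
\[
\cE_n(\omega):=\mathbb{E}\Big[\prod_j\omega(z_j)\Big]=\frac{1}{Z_n}\det\Big(\int_\C z^j\bar z^k\,\omega\, e^{-nQ}dV\Big)_{j,k=0}^{n-1}
\]
when $\omega$ is singular. In one dimension the singularities are points, and the answer is the Fisher--Hartwig formula \cite{FH,DIK}. In two dimensions the singular set has a geometry of its own, and two kinds of singular sets have been treated precisely.

The first kind is finite sets. Webb and Wong \cite{WW} treated $\omega=|z-p|^b$ for the Ginibre ensemble and found a factor $n^{b^2/8}$. Merging points were studied by Dea\~no and Simm \cite{DS}, and several points with a general potential by Bourgade, Dubach, Hartung and Keles \cite{BDHK}. The second kind is centered circles, for rotation-invariant $Q$. Jumps along circles were analyzed in \cite{FL,Ch,CL,No2}. Root-type singularities along a circle were introduced by Byun and Charlier \cite{BC}, who obtained $\exp(C_1n+C_2\sqrt n+C_3+o(1))$ for the Mittag-Leffler ensemble and integer exponents. They conjectured that parabolic cylinder functions appear for real exponents, and Noda \cite{No1} proved this for general radial potentials. In all these works on circles the moment matrix is diagonal.

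For other shapes less is known. Charles and Estienne \cite{CE} considered jumps along smooth hypersurfaces of K\"ahler manifolds, and obtained the first two terms together with complete expansions of the cumulants. Marzo, Molag and Ortega-Cerd\`a \cite{MMO} found the leading term of the number variance for general potentials and sets. Corners have been studied in the physics literature \cite{RS,BESW}. To our knowledge, no published work determines the form of the asymptotics for a general singular set. We do so here, to all orders and in every dimension.

\medskip We treat the following two settings together.
\begin{itemize}
\item[(I)] $X=\C$, $d=1$, $Q$ is continuous with $\liminf_{z\to\infty}Q(z)/\ln|z|^2>1$, and $H_n$ is the space of polynomials of degree $<n$. The bulk $\Omega$ is an open subset of the support of the equilibrium measure on which $Q$ is smooth and strictly subharmonic. We allow $dV=v\,d^2z$, where $0\le v\le C(1+|z|)^C$ is measurable, and smooth and positive on $\Omega$.
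\item[(II)] $X=\Omega$ is a compact complex manifold of dimension $d$ with a smooth volume form $dV$, and $H_n=H^0(X,L^n)$. The line bundle $L$ has a smooth metric of positive curvature, written locally as $e^{-Q}$.
\end{itemize}
The $z_j$ form the determinantal process given by the orthogonal projection onto $H_n$ in $L^2(e^{-nQ}dV)$. In case (I) this is \eqref{law}. Thus $\cE_n(\omega)=\det T_n(\omega)$, where $T_n(\omega)$ is the compression to $H_n$ of multiplication by $\omega$. We give $\Omega$ the Riemannian metric $\sum Q_{j\bar k}dz_jd\bar z_k$. Let $\mu$ be $\pi^{-d}$ times its volume measure, and let $dS$ be its $(2d-1)$-dimensional measure. In case (I), $\mu$ is the equilibrium measure on $\Omega$.

Throughout, ``subanalytic'' means globally subanalytic; see Appendix \ref{app}. Examples are the indicator functions of bounded sets defined by finitely many analytic inequalities.

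\begin{definition}\label{def:weight}
A family $(\omega_\lambda)_{\lambda\in[0,1]}$ is a \emph{Fisher--Hartwig weight} if $\omega_\lambda=1$ outside a fixed compact set $K\subset\Omega$, and if near every point of $\Omega$, in holomorphic coordinates,
\begin{equation}\label{weight}
\omega_\lambda(x)=e^{G(\sigma(x,\lambda))}\prod_{j}|f_j(x,\lambda)|^{a_j}.
\end{equation}
Here the product is finite, $a_j\in\R$, $G$ is a smooth real function, $\sigma$ is a bounded subanalytic map, and the $f_j$ are real-analytic with $f_j(\cdot,\lambda)\not\equiv0$ for every $\lambda$. We also require that, uniformly in $\lambda$ and in small balls $B$,
\begin{equation}\label{negative}
\frac1{|B|}\int_B\prod_j|f_j|^{a_j}\le C\prod_j\big(\sup_B|f_j|\big)^{a_j}.
\end{equation}
\end{definition}

Condition \eqref{negative} is void if all $a_j\ge0$. It holds for all exponents $>-1$ along smooth or normally crossing hypersurfaces, and for $|z-p|^b$ with $b>-2d$. In these cases it is just the condition of integrability.

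\begin{theorem}\label{thm:main}
In setting (I) or (II), let $(\omega_\lambda)$ be a Fisher--Hartwig weight, and let $\lambda=n^{-\theta}$ with $\theta\in\mathbb{Q}_{>0}$. There are exponents $0\le\alpha_0<\alpha_1<\dots\to+\infty$ and polynomials $P_k$ such that, as $n\to+\infty$,
\begin{equation}\label{expansion}
\ln\cE_n(\omega_\lambda)\sim\sum_{k=0}^{\infty}n^{d-\alpha_k}P_k(\ln n).
\end{equation}
The $\alpha_k$ lie in the $\mathbb{Q}$-vector space $\Lambda$ spanned by $1$ and the $a_j$.
\end{theorem}

The parameter $\lambda$ allows singularities to merge at any rational speed. In the remaining statements $\omega$ does not depend on $\lambda$. Let
\[
\fw_{a,u}(t):=|t|^ae^{u\mathbf 1_{t>0}},\qquad \phi(t):=\sqrt{2/\pi}\,e^{-2t^2},\qquad c(a,u):=\int_\R\ln\frac{(\phi*\fw_{a,u})(t)}{\fw_{a,u}(t)}\,dt .
\]
In terms of the parabolic cylinder function,
\[
(\phi*\fw_{a,u})(t)=\frac{\Gamma(a+1)}{2^a\sqrt{2\pi}}\,e^{-t^2}\big(e^uD_{-a-1}(-2t)+D_{-a-1}(2t)\big).
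\]
The weight $\omega$ is smooth and positive outside a compact subanalytic set $\Sigma$ of dimension at most $2d-1$. At $dS$-almost every point of $\Sigma$ we have $\omega\sim\mathrm{const}\cdot\fw_{a,u}(y)$ as the signed distance $y$ tends to $0$, for some $a>-1$ and $u\in\R$ depending on the point (Lemma \ref{A:facts}).

\begin{theorem}\label{thm:surface}
For every Fisher--Hartwig weight $\omega$ there is $\delta>0$ such that
\[
\ln\cE_n(\omega)=C_1n^d+C_2n^{d-\frac12}+\bigO(n^{d-\frac12-\delta}),\qquad C_1=\int\ln\omega\,d\mu,\quad C_2=\frac1{\pi^d}\int_\Sigma c(a,u)\,dS .
\]
\end{theorem}

For $Q=|z|^{2b}$ and the circle $|z|=r$ this gives $C_2=2br^bc(a,u)$, in agreement with \cite{BC}.

Now let $d=1$. We call a Fisher--Hartwig weight \emph{ordinary} if $\Sigma$ consists of finitely many regular analytic arcs and a finite set $\mathcal V$ of vertices, with the following two properties.
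\begin{itemize}
\item Near each point of $\Sigma\setminus\mathcal V$, the set $\Sigma$ is a smooth curve and $\ln\omega-\ln\fw_{a,u}(y)$ is smooth, for some constants $a,u$.
\item Near $p\in\mathcal V$, in polar coordinates $z=p+re^{i\vartheta}$, the arcs (if any) are given by $\vartheta=\vartheta_j(r)$, with the $\vartheta_j(0)$ distinct. Moreover $\ln\omega=b\ln r+F(r,\vartheta)$ for some constant $b$. The function $F$ is smooth up to $r=0$ away from the arcs, and $F_j:=F-\ln\fw_{a_j,u_j}(\vartheta-\vartheta_j(r))$ is smooth up to $r=0$ near the $j$-th arc.
\end{itemize}
This includes point singularities, corners, junctions and transversal crossings. Define
\begin{equation}\label{gamma}
\gamma_p:=\frac{b^2}{8}+\frac1{16\pi}\,\mathrm{f.p.}\!\int_0^{2\pi}\big(\partial_\vartheta F(0,\vartheta)\big)^2d\vartheta+\frac1{8\pi}\sum_ju_j\,\partial_\vartheta F_j(0,\vartheta_j(0)).
\end{equation}
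The finite part is obtained by removing the intervals $|\vartheta-\vartheta_j(0)|<\eta$, subtracting $\sum_j2a_j^2/\eta$, and letting $\eta\to0$.

\begin{theorem}\label{thm:FH}
If $d=1$ and $\omega$ is ordinary, there are $C_3\in\R$ and $\delta>0$ such that
\[
\cE_n(\omega)=n^{\sum_{p\in\mathcal V}\gamma_p}\exp\big(C_1n+C_2\sqrt n+C_3+\bigO(n^{-\delta})\big).
\]
\end{theorem}

For example, a factor $|z-p|^{b_0}$ at a transversal crossing of curves with exponents $a_j$ has $\gamma_p=b_0(b_0+2\sum a_j)/8$. With no curves this is the exponent of \cite{WW}. A weight equal near $0$ to $|\mathrm{Im}\,z|^a\exp(u\mathbf 1_{\vartheta_1<\arg z<\vartheta_2})$, with $0<\vartheta_1<\vartheta_2<\pi$, has $\gamma_0=\frac{au}{8\pi}(\cot\vartheta_1-\cot\vartheta_2)$.

For weights that are not ordinary, the classical form of the asymptotics can fail.

\begin{proposition}\label{prop:example}
Let $Q=|z|^2$, $a>0$ and $q\in\{2,3,\dots\}$. Let $\omega$ be a Fisher--Hartwig weight which is smooth and positive away from $0$, and equals $((\mathrm{Re}\,z)^2+(\mathrm{Im}\,z)^{2q})^{a/2}$ near $0$. Then $\ln\cE_n(\omega)-C_1n\sim C\,n^{\frac12-\frac1{2q}}$ for some $C>0$.
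\end{proposition}

\begin{remark}
The expansion of $Z_n$ for regular analytic potentials with a connected droplet was recently obtained in \cite{BHWY}. For these potentials, Theorem \ref{thm:main} therefore gives the complete expansion of the singular determinant itself. We do not treat singularities on the edge of the droplet, hard walls or complex exponents, and we do not evaluate $C_3$.
\end{remark}

\subsection*{Outline of the proof of Theorem \ref{thm:main}.}

We first show that $\ln\cE_n$ is, up to $\bigO(n^{-\infty})$, the integral over $x$ of a fixed nonlinear functional $\Phi$, evaluated at the weight seen from $x$ at scale $n^{-1/2}$. This step uses peak sections, as in \cite{Tian,AHM}.

As $x$ approaches a singular point of $\Sigma$, the rescaled weight can degenerate in many ways, and we do not classify them. Instead we show that $\Phi$ is infinitely differentiable in Whitney's sense with respect to the norms of tempered distributions, uniformly over all rescaled weights. In these weak norms the rescaled weight depends on $(x,n)$ through powers and logarithms of subanalytic functions. Resolution of singularities shows that this structure survives the application of $\Phi$, and it then survives integration over $x$.

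For integrals that are linear in the singular data, expansions of this type are classical \cite{Mal,Mel}. Our Lemma \ref{lem:int} adapts the method of Lion--Rolin and Cluckers--Miller \cite{LR,CM,CCRS} to smooth, vector-valued amplitudes. The passage to determinants rests on Lemmas \ref{lem:Taylor} and \ref{lem:comp}.

\paragraph{Outline of the paper.} Section \ref{sec:prelim} introduces $\Phi$, and Section \ref{sec:global} expresses $\ln\cE_n$ in terms of it. Section \ref{sec:local} develops the calculus of powers and logarithms. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the other results in Section \ref{sec:coeff}.

\section{Preliminaries}\label{sec:prelim}

We write $h=n^{-1/2}$ and $\langle w\rangle=(1+|w|^2)^{1/2}$. The positive constants $c,C$ may vary from line to line, and do not depend on $\lambda$, which we often omit.

We work in finitely many coordinate balls, such that \eqref{weight} holds on a slightly larger ball. By compactness, the orders of vanishing of the $f_j(\cdot,\lambda)$ there are bounded by some $\nu\ge1$. Put
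\[
m_j(x,r):=\Big(\sum_{|\beta|\le\nu}r^{2|\beta|}|\partial^\beta f_j(x)|^2\Big)^{1/2},\qquad m:=\prod_jm_j^{a_j}.
\]
The $m_j$ are subanalytic, and $cr^\nu\le m_j\le C$ for $r\le1$.

\begin{lemma}\label{lem:m}
For small $r$ and $B=B(x,r)$ we have $m_j(x,r)\asymp\sup_B|f_j|$, and $r^k\sup_B|\nabla^kf_j|\le Cm_j(x,r)$ for $k\le2$. Moreover,
\begin{gather}
m(x',r)\le C\langle (x'-x)/r\rangle^Cm(x,r),\qquad \big|B\cap\{|f_j|<\epsilon\, m_j(x,r)\}\big|\le C\epsilon^{1/\nu}|B|,\label{sublevel}\\
\frac1{|B|}\int_B\Big(\frac{\omega}{m(x,r)}+\Big|\ln\frac{\omega}{m(x,r)}\Big|\Big)\le C.\label{average}
\end{gather}
\end{lemma}

\begin{proof}
Taylor's formula and $m_j\ge cr^\nu$ give $m_j(x+r\xi,r)\le C\langle\xi\rangle^{\nu+1}m_j(x,r)$. Exchanging the two points gives the reverse bound, hence the first inequality in \eqref{sublevel}.

On the unit ball, $f_j(x+r\xi)/m_j(x,r)$ is within $\bigO(r)$ in $C^{\nu+1}$ of a polynomial of degree at most $\nu$ and of norm $\asymp1$. This gives the bounds on the suprema. It also shows that on every ball of a fixed small radius, some directional derivative of order at most $\nu$ is bounded below. The second inequality in \eqref{sublevel} is then van der Corput's sublevel set estimate, applied on parallel lines. Together with \eqref{negative}, it implies \eqref{average}.
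\end{proof}

\subsection{Useful lemmas on weighted Fock spaces}

Integrals over $\C^d$ are taken with respect to $\pi^{-d}$ times Lebesgue measure. A function $W\ge0$ on $\C^d$ is \emph{$A$-admissible} if there is a measurable function $M>0$ such that, for all $w,w'$,
\begin{equation}\label{adm}
M(w)\le A\langle w-w'\rangle^AM(w'),\qquad \int_{B(w,1)}\Big(\frac WM+\ln^+\frac MW\Big)\le A .
\end{equation}
Let $\cW_A$ be the set of such $W$ for which one can take $M(0)=1$. A positive linear combination of two $A$-admissible weights is $2A$-admissible, with the same combination of the functions $M$.

Let $H_W$ be the space of functions $F=(\text{entire})\cdot e^{-|w|^2/2}$ with $\|F\|_W^2=\int|F|^2W<\infty$. Let $K_W$ be its reproducing kernel, and put $\kappa(W):=K_W(0,0)$. The kernel $P=K_1$ is that of the Fock projection, and $|P(w,w')|=e^{-|w-w'|^2/2}$. The next lemma uses the argument of Combes and Thomas \cite{CT}; for related estimates see \cite{Christ}.

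\begin{lemma}\label{lem:decay}
If $W$ is $A$-admissible, then
\[
|\partial^\beta K_W(w,w')|\le C\,\frac{(\langle w\rangle+\langle w'\rangle)^{|\beta|}}{\sqrt{M(w)M(w')}}\,e^{-c|w-w'|},
\]
where $c$ and $C$ depend only on $A$, $d$ and $\beta$.
\end{lemma}

\begin{proof}
The function $\ln|F|^2+|w|^2$ is subharmonic. By Jensen's inequality and \eqref{adm},
\[
|F(w)|^2M(w)\le C\int_{B(w,1)}|F|^2W .
\]
Also $\sup_{B(w,1)}|F|^2\le C\int_{B(w,2)}|F|^2$. Hence $\|F\|_W\asymp\|F\|_M$.

Let $\widetilde P=M^{1/2}PM^{-1/2}$ on $L^2(\C^d)$, let $J=PM^{-1/2}:L^2\to H_W$, and let
\[
R=J^*J+(1-\widetilde P)^*(1-\widetilde P).
\]
By \eqref{adm}, the operators $\widetilde P$, $J^*J=M^{-1/2}PWPM^{-1/2}$ and $R-1$ have kernels bounded by $Ce^{-|w-w'|^2/8}$. Since $\|Jf\|_W\ge c\|\widetilde Pf\|$, we have $R\ge c$. Let $\psi$ be bounded with a small Lipschitz constant. By Schur's test $e^{\psi}Re^{-\psi}-R$ has small norm, so $\|e^{\psi}R^{-1}e^{-\psi}\|\le C$.

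Put $j_w=M^{-1/2}P(\cdot,w)$, so that $(Jf)(w)=\langle f,j_w\rangle$. For $F\in H_W$, the function $f=M^{1/2}F$ satisfies $Jf=F$ and $(1-\widetilde P)f=0$. Therefore $F(w')=\langle Rf,R^{-1}j_{w'}\rangle=\langle F,JR^{-1}j_{w'}\rangle_W$, that is,
\[
K_W(w,w')=\langle R^{-1}j_{w'},j_w\rangle .
\]
Taking $\psi=c\min(|\cdot-w'|,|w-w'|)$ proves the claim for $\beta=0$. The general case follows from Cauchy's estimates on balls of radii $\langle w\rangle^{-1}$ and $\langle w'\rangle^{-1}$.
\end{proof}

If $W$ and $W'$ are admissible, this decay shows that each kernel reproduces the other. In operator notation,
\begin{equation}\label{resolvent}
K_{W'}=K_W-K_W(W'-W)K_{W'} .
\end{equation}
For admissible $W_1,W_0$, let $W_s=sW_1+(1-s)W_0$ and define
\begin{align}
\Phi(W_1,W_0)&:=\int_0^1\big[K_{W_0}(W_1-W_0)K_{W_s}\big](0,0)\,ds\label{Phi}\\
&=\int_0^1\big(\kappa(W_0)-\kappa(W_s)\big)\frac{ds}{s}=\int_0^\infty\Big(\frac{\kappa(W_0)}{1+t}-\kappa(W_1+tW_0)\Big)dt.\nonumber
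\end{align}
The last formula, together with $t\kappa(W_1+tW_0)\to\kappa(W_0)$, shows that
\begin{equation}\label{scale}
\Phi(cW_1,W_0)=\Phi(W_1,W_0)+\kappa(W_0)\ln c,\qquad c>0.
\end{equation}
Both $\kappa$ and $\Phi$ are invariant under unitary maps of $\C^d$ and under $w\mapsto\bar w$.

Let $\cB_N$ be the Banach space of tempered distributions that are bounded with respect to the norm $\max_{|\beta|\le N}\sup\langle w\rangle^N|\partial^\beta\psi|$ on test functions. We always take $N>A+2d$, so that $\cW_A$ is bounded in $\cB_N$.

\begin{lemma}\label{lem:Taylor}
For $\bW=(W_1,W_0)\in\cW_A^2$, let $\mathcal F(\bW)$ be either $\Phi(W_1,W_0)$ or $\kappa(W_0)$. Fix $k$ and $N$.
\begin{itemize}
\item[(i)] There are continuous polynomials $\mathcal F^k_{\bW}$ of degree at most $k$ on $\cB_N^2$, with uniformly bounded coefficients, such that $\mathcal F_{\bW}^k(\bW)=\mathcal F(\bW)$ and
\[
|\mathcal F^k_{\bW'}(\mathbf V)-\mathcal F^k_{\bW}(\mathbf V)|\le C\big(\|\bW'-\bW\|+\|\mathbf V-\bW\|\big)^{k+1}
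\]
for $\bW,\bW'\in\cW_A^2$ and $\mathbf V$ in a bounded subset of $\cB_N^2$. For $\mathbf V=\bW'$ this is a Taylor formula. In particular $\mathcal F$ is Lipschitz.
\item[(ii)] Let $U:\R^s\to\cB_N^2$ be $C^{k+1}$, and let $Z\subset\R^s$ be bounded with $U(Z)\subset\cW_A^2$. Then $\mathcal F\circ U|_Z$ extends to a $C^k$ function on $\R^s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K^0,\dots,K^j$ be kernels of weights in $\cW_{2A}$. By Lemma \ref{lem:decay}, the function $K^0(0,w_1)K^1(w_1,w_2)\cdots K^j(w_j,0)$ lies in a fixed bounded subset of the Schwartz space. Hence
\begin{equation}\label{chain}
\big|[K^0\delta_1K^1\cdots\delta_jK^j](0,0)\big|\le C\|\delta_1\|\cdots\|\delta_j\|,\qquad\delta_i\in\cB_N .
\end{equation}
In the definition of $\kappa$ or in \eqref{Phi}, replace $W_1-W_0$ by $V_1-V_0$, and each $K_{W_s}$, $0\le s\le1$, by the formal series
\begin{equation}\label{Neumann}
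\sum_{j\ge0}K_{W_s}\big((W_s-V_s)K_{W_s}\big)^j .
\end{equation}
Let $\mathcal F_{\bW}^k(\mathbf V)$ be the sum of the terms of degree at most $k$ in $\mathbf V-\bW$.

In $\mathcal F^k_{\bW'}(\mathbf V)$, expand every $K_{W'_s}$ by iterating \eqref{resolvent} $k+1$ times. As a formal series in $W_s-W_s'$ and $W_s'-V_s$, the series \eqref{Neumann} for $\bW'$ then becomes the one for $\bW$. So the terms of total degree at most $k$ add up to $\mathcal F^k_{\bW}(\mathbf V)$. The finitely many other terms are bounded by \eqref{chain}. This proves (i).

For $e\in Z$, let $p_e$ be the Taylor polynomial of degree $k$ of $\mathcal F^k_{U(e)}\circ U$ at $e$. By (i), $|p_e-p_{e'}|\le C|e-e'|^{k+1}$ on $B(e,|e-e'|)$. Since these are polynomials, $|\partial^\beta(p_e-p_{e'})(e)|\le C|e-e'|^{k+1-|\beta|}$. These jets extend by continuity to $\overline Z$, and Whitney's extension theorem gives (ii).
\end{proof}

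\begin{lemma}\label{lem:1d}
If $W(w)=\fw(\mathrm{Re}\,w_1)$ is admissible, then $\Phi(W,1)=\big(\phi*\ln(\phi*\fw)\big)(0)$.
\end{lemma}

\begin{proof}
The Bargmann transform is a unitary map $f\mapsto F$ from $L^2(\R^d)$ onto $H_1$. We normalize it so that the marginal of $|F|^2$ in $\mathrm{Re}\,w$ is $|f|^2*\phi^{\otimes d}$, and $F(0)=\int f\sqrt{\phi^{\otimes d}}$. Then $\|F\|^2_{W+t}=\int|f(y)|^2((\phi*\fw)(y_1)+t)dy$. Hence $\kappa(W+t)=\int\phi/(\phi*\fw+t)$, and it remains to integrate over $t$.
\end{proof}

\section{Global analysis: reduction to the functional $\Phi$}\label{sec:global}

In a chart, write $dV=v\,d^{2d}z$. Let $R_x(\zeta)=\bigO(|\zeta|^3)$ be the remainder in the second order Taylor expansion of $Q(x+\zeta)$. Choose matrices $A_x$, smooth in $x$, such that $\sum Q_{j\bar k}(x)\xi_j\bar\xi_k=|w|^2$ when $\xi=A_xw$. Put $z=x+h\xi$. Then $nQ(z)-|w|^2-h^{-2}R_x(h\xi)$ is the real part of a holomorphic polynomial.

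Let $\chi$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Define
\begin{align}
W_0(w)&:=\exp\Big(\chi(h^{1/4}\xi)\Big[\ln\frac{v(z)}{v(x)}-\frac{R_x(h\xi)}{h^2}\Big]\Big),\label{W0}\\
W_1(w)&:=\begin{cases}W_0(w)\,\omega(z),&|\xi|\le h^{-1/4},\\ m(x+h^{3/4}\xi/|\xi|,h),&|\xi|>h^{-1/4}.\end{cases}\label{W1}
\end{align}
We have $W_0=1+\bigO(h^{1/4})$ uniformly. By Lemma \ref{lem:m}, $W_0$ and $W_1/m(x,h)$ belong to $\cW_A$ for a fixed $A$. For the latter, take $M(w)=m(x+h\xi^\flat,h)/m(x,h)$, where $\xi^\flat$ is the point of $\overline{B(0,h^{-1/4})}$ closest to $\xi$.

Fix $\rho\in C_c^\infty(\Omega)$ equal to $1$ near $K$. An integral against $\rho$ is understood as a finite sum of integrals over charts, by a smooth partition of $\rho$.

\begin{proposition}\label{prop:local}
As $n\to+\infty$, uniformly in $\lambda$,
\[
\ln\cE_n(\omega)=n^d\int\rho(x)\,\Phi(W_1,W_0)\,d\mu(x)+\bigO(n^{-\infty}).
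\]
\end{proposition}

\begin{proof}
All pointwise norms below include the factor $e^{-nQ/2}$.

\emph{Step 1: a priori bounds.} For smooth sections $f$ supported in a fixed compact subset of $\Omega$, and for large $n$,
\begin{equation}\label{Horm}
\mathrm{dist}(f,H_n)\le C\|\bar\partial f\|.
\end{equation}
In case (II) this is the H\"ormander--Kodaira estimate. In case (I), the equilibrium potential $\check Q$ is subharmonic and satisfies $\check Q\le Q$, $\check Q=Q$ on $\Omega$, and $\check Q=\ln|z|^2+\bigO(1)$ at infinity. By \cite[Theorem 4.4.2]{Hor} there is $g$ with $\bar\partial g=\bar\partial f$ and
\[
\int|g|^2e^{nQ-(n-2)\check Q}\langle z\rangle^{-4}d^2z\le C\|\bar\partial f\|^2 .
\]
So $f-g$ is a polynomial of degree $<n$. By the growth of $Q$, we have $v\le Ce^{nQ-(n-2)\check Q}\langle z\rangle^{-4}$ for large $n$, and \eqref{Horm} follows.

The interior estimate for $\bar\partial$ on a ball of radius $h$ gives, for every smooth section $f$ and for $y$ in a compact subset of $\Omega$,
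\begin{equation}\label{point}
|f(y)|^2\le Cn^d\|f\|^2+C\sup_{B(y,h)}|\bar\partial f|^2 .
\end{equation}
Let $\omega_s=1+s(\omega-1)$ and $T_s=T_n(\omega_s)$. The weight $\omega$ is integrable on $K$. By \eqref{sublevel}, the set $\{\omega<n^{-C}\}\subset K$ has measure at most $n^{-2d}$ if $C$ is large. Hence \eqref{point} gives $n^{-C}\le T_s\le n^C$ for $0\le s\le1$.

\emph{Step 2: Bergman functions.} Let $B_s(x)=\sup_{p\in H_n}|p(x)|^2/\int|p|^2\omega_s\,dV$. We claim that, uniformly for $s\in[0,1]$ and $x\in\mathrm{supp}\,\rho$,
\begin{equation}\label{Berg}
B_s\,dV=n^d\big(\kappa(W_s)+\bigO(n^{-\infty})\big)d\mu .
\end{equation}
Let $L=ch^{-1/4}$ with $c$ small. On $|w|\le L$, a holomorphic section $p$ corresponds to a function $F=(\text{holomorphic})\cdot e^{-|w|^2/2}$, in such a way that $|p|^2\omega_sdV$ becomes $|F|^2W_s$ and $|p(x)|^2dV=n^d|F(0)|^2d\mu$. Note that $n^{-C}\le\kappa(W_s)\le n^C$, since $n^{-C}\le m(x,h)\le n^C$.

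For the lower bound, cut off $K_{W_s}(\cdot,0)$ smoothly in $L/2\le|w|\le L$. By Lemma \ref{lem:decay}, the resulting section $f$ has $\bar\partial f=\bigO(n^{-\infty})$. By \eqref{Horm} and \eqref{point}, there is $p\in H_n$ with $p-f=\bigO(n^{-\infty})$ both in $L^2$ and uniformly on $\mathrm{supp}\,\rho$. This also holds in $L^2(\omega_s)$, and the lower bound follows.

For the upper bound, let $\int|p|^2\omega_sdV=1$ and put $\widetilde F=P(\mathbf 1_{|w|\le L}F)\in H_{W_s}$. Since $\|p\|\le n^C$, we have $|\widetilde F|\le n^C$. The mean value property on $B(w,L/2)$ shows that $\widetilde F(w)=F(w)+\bigO(n^{-\infty})$ for $|w|\le L/2$. By Lemma \ref{lem:decay},
\[
F(0)=\int_{|w|\le L/2}K_{W_s}(0,w)F(w)W_s(w)+\bigO(n^{-\infty}).
\]
The Cauchy--Schwarz inequality gives $|F(0)|^2\le\kappa(W_s)+\bigO(n^{-\infty})$. This proves \eqref{Berg}.

\emph{Step 3: the determinant.} We have
\[
\frac{d}{ds}\ln\det T_s=\tr\big(T_n(\omega-1)T_s^{-1}\big)=\frac1s\int_X(B_0-B_s)\,dV .
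\]
Let $k_y$ be the reproducing kernel of $H_n$ at $y\in K$. For $s=0$, the section $p$ built in Step 2 at $y$ is extremal up to a factor $1+\bigO(n^{-\infty})$. So $k_y$ is within $\bigO(n^{-\infty})$ of a multiple of $p$, and $\|(1-\rho)k_y\|=\bigO(n^{-\infty})$. Since $T_n(\omega-1)=\int_K(\omega-1)\,k_y\otimes k_y^*\,dV$, it follows that
\[
\frac1s\int_X(1-\rho)(B_0-B_s)\,dV=\tr\big(T_n(1-\rho)T_n(\omega-1)T_s^{-1}\big)=\bigO(n^{-\infty}).
\]
Fix a large $\ell$. For $s\ge n^{-\ell}$ we apply \eqref{Berg} to the remaining integral. The range $s\le n^{-\ell}$ contributes $\bigO(n^{C-\ell})$, both to $\ln\det T_1$ and to \eqref{Phi}. As $\ell$ is arbitrary, the claim follows.
\end{proof}

\section{Local analysis: powers and logarithms}\label{sec:local}

An \emph{index set} is a subset of $\Lambda$ with finitely many elements below any given real number. Finite unions and sums of index sets are index sets. So is the semigroup generated by the positive elements of an index set.

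\begin{definition}
Let $Y$ be a bounded subanalytic set. A function $F$ on $Y$ is \emph{tame} if there are bounded subanalytic functions $g_1,\dots,g_s:Y\to(0,\infty)$, a bounded subanalytic map $\sigma$ on $Y$ and an index set $\mathcal A$ such that, for every $k$, $F$ is a finite sum of terms
\begin{equation}\label{tame}
\prod_{i=1}^sg_i^{\alpha_i}(\ln g_i)^{p_i}\cdot\Psi(\sigma),\qquad\alpha_i\in\mathcal A,\quad p_i\in\N,\quad\Psi\in C^k .
\end{equation}
We allow $F$ to take values in tempered distributions. In that case $\Psi$ must be $C^k$ with values in $\cB_N$, for some $N=N(k)$.
\end{definition}

It is important that $g_i$, $\sigma$ and $\mathcal A$ do not depend on $k$. Indicator functions may be included in $\sigma$, so tameness can be checked on the pieces of a finite subanalytic partition. Fixed powers and logarithms of unbounded subanalytic functions $g>0$ are also allowed, because $g=\min(g,1)/\min(1/g,1)$.

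\begin{lemma}\label{lem:int}
Let $F(y,x)$ be tame. There is a tame function of $y$ which equals $\int F(y,x)dx$ whenever this integral converges absolutely. For distributions, this is meant after pairing with a test function.
\end{lemma}

\begin{proof}
By Fubini's theorem we may assume $x\in\R$. Below, $k'$ denotes integers that tend to infinity with $k$.

Apply Lemma \ref{A:prep} to the $g_i$ and to the components of $\sigma$, and consider one cell $t_-<t<t_+$. Thus $g_i=c_i(y)t^{q_i}U_i$. If a prepared function $ct^qU$ is bounded, then so is $ct_+^q$ when $q\ge0$, and so is $ct_-^q$ when $q<0$. Therefore $\sigma$ is a smooth function of $(b,\tau_+,\tau_-)$, after we enlarge the bounded subanalytic map $b(y)$. Each term \eqref{tame} becomes a sum of terms
\[
\prod_i(c_it^{q_i})^{\alpha_i}\cdot(\text{polynomial in }\ln c_i,\ \ln t)\cdot\Psi(b,\tau_+,\tau_-),\qquad\Psi\in C_c^k .
\]

The product $r=\tau_+\tau_-$ does not depend on $t$. We claim that
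\[
\Psi(b,\tau_+,\tau_-)=\Psi_+(b,r,\tau_+)+\Psi_-(b,r,\tau_-),\qquad\Psi_\pm\in C_c^{k'} .
\]
If $t_-\equiv0$, we take $\Psi_-=0$. Otherwise, write
\[
\Psi=\Psi(b,\tau_+,0)+\big[\Psi(b,0,\tau_-)-\Psi(b,0,0)\big]+r\Psi_1,\qquad\Psi_1\in C^{k-2},
\]
and iterate $j=\lfloor k/3\rfloor$ times. The last term is $r^j\Psi_j(b,\tau_+,r/\tau_+)$, where $\Psi_j$ may be taken with compact support. It is supported in $|r|\le C|\tau_+|$, so it is a $C^{j-1}$ function of $(b,r,\tau_+)$. We include it in $\Psi_+$.

Next, let $\eta\in\R$ and $\Psi\in C_c^k$. Then $\tau^{\eta-1}(\ln\tau)^j\Psi(\tau)$ has a primitive $\tau^\eta\sum_{i\le j+1}(\ln\tau)^i\Psi_i(\tau)$, where the $\Psi_i$ are $C^{k'}$ jointly with the parameters, and $k'=\lfloor k/2\rfloor-1$ does not depend on $\eta$. Indeed, if $\eta<-k'$, take
\[
-\tau^\eta\int_1^\infty s^{\eta-1}(\ln\tau+\ln s)^j\,\Psi(\tau s)\,ds .
\]
If $\eta\ge-k'$, subtract from $\Psi$ its Taylor polynomial of degree $k'$ at $0$. Integrate the monomials explicitly, and integrate the remainder from $0$ by the same substitution.

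Since $dt/t=\pm p\,d\tau_\pm/\tau_\pm$, the function $F$ has on the cell a primitive in $t$ which is a sum of terms
\[
t\prod_i(c_it^{q_i})^{\alpha_i}\cdot(\text{polynomial in }\ln c_i,\ \ln t,\ \ln t_\pm)\cdot\widetilde\Psi(b,r,\tau_\pm),\qquad\widetilde\Psi\in C^{k'}.
\]
Its value at $t_+$ is tame, because the $c_it_+^{q_i}$ are bounded. The same holds at $t_-$ if $t_->0$.

If $t_-\equiv0$, then all $q_i\ge0$, so $\sum\alpha_iq_i$ is bounded below independently of $k$. By a Taylor expansion of bounded order, the primitive is a finite combination of the functions $\tau_+^\eta(\ln\tau_+)^i$ with $\eta\le0$, plus $o(1)$, as $\tau_+\to0$. If the integral converges, the limit is the coefficient with $\eta=i=0$. This coefficient is again of the form \eqref{tame}.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $Y\subset\R^r$ be bounded and subanalytic, and let $\bW:Y\to\cW_A^2$ be tame. Then $\Phi(W_1,W_0)$ and $\kappa(W_0)$ are tame outside a subanalytic set of dimension $<r$.
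\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a cube.} We may assume $\dim Y=r$. Let $\Gamma$ be the graph of $(g_1,\dots,g_s,\sigma)$. Lemma \ref{A:unif} gives an analytic map $\pi$ from a compact $r$-dimensional manifold onto $\overline\Gamma$. The components on which $\pi$ has generic rank $<r$ have images of dimension $<r$, and we discard them. On the others $\pi^{-1}(\Gamma)$ is dense, because $\dim(\overline\Gamma\setminus\Gamma)<r$.

The $g_i$ and $\sigma$ are coordinates on $\overline\Gamma$, so they pull back to analytic functions. By Lemma \ref{A:unif} again, we may assume that each $g_i$ is locally a monomial times a unit. Cover the manifold by finitely many coordinate cubes, and remove the coordinate hyperplanes. We are left with finitely many cubes $(0,1]^r$, on each of which $\pi^{-1}(\Gamma)$ is dense. By subanalytic choice of preimages, it suffices to represent our two functions on $\pi^{-1}(\Gamma)$ in the form \eqref{tame}, with $g_i$ and $\sigma$ replaced by the coordinates $y_i$.

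Fix a large $k$. On this dense set, $\bW$ equals a finite sum
\begin{equation}\label{cube}
\sum_{\alpha,p}y^\alpha(\ln y)^p\,\Psi_{\alpha,p}(y),\qquad\Psi_{\alpha,p}\in C^k(\R^r;\cB_N^2),
\end{equation}
with exponents in an index set that does not depend on $k$. The sum is continuous on $(0,1]^r$, and $\cW_A$ is bounded in $\cB_N$. Hence the sum is bounded on the whole cube.

\emph{Step 2: removal of unbounded terms.} Expand each $\Psi_{\alpha,p}$ in $y_1$ at $0$, to a fixed order so large that all remainder terms have a positive exponent of $y_1$. By boundedness as $y_1\to0$, the total coefficient of $y_1^\eta(\ln y_1)^i$ vanishes whenever $\eta\le0$ and $(\eta,i)\ne(0,0)$. We delete these terms, and repeat the procedure for $y_2,\dots,y_r$. The later steps do not change the exponents of the earlier variables.

We obtain a sum \eqref{cube} in which, for each term and each $i$, either $\alpha_i=p_i=0$ or $\alpha_i\ge\alpha_*>0$. The new index set, the number $\alpha_*$ and the number of lost derivatives do not depend on $k$.

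\emph{Step 3: composition.} Let $\zeta_i(y_i)$ be the vector of all functions $y_i^{\alpha_i}(\ln y_i)^{p_i}$ with $\alpha_i>0$ that occur. These are bounded, and $\bW=U(y,\zeta(y))$, where $U$ is polynomial in $\zeta$ and $C^{k-C}$ in $y$. By Lemma \ref{lem:Taylor}(ii), each of our two functions equals $\Theta(y,\zeta(y))$ for some $\Theta\in C^{k-C}$.

Given $k'$, choose $\ell$ with $\ell\alpha_*>k'$, and then take $k$ large. Apply Taylor's formula at $0$, with remainder of order $\ell$, in each group of variables $\zeta_i$. This writes $\Theta$ as a sum of terms
\[
\prod_{i\notin I}\zeta_i^{\beta_i}\cdot\Big[\prod_{i\in I}\zeta_i^{\beta_i}\cdot\Theta_{I,\beta}\big(y,(\zeta_i)_{i\in I}\big)\Big],
\]
where $I\subset\{1,\dots,r\}$, $|\beta_i|=\ell$ for $i\in I$, and $\Theta_{I,\beta}\in C^{k'}$. Substitute $\zeta=\zeta(y)$. For $i\in I$, each derivative in $y_i$ costs at most a factor $1/y_i$. Since $\ell\alpha_*>k'$, the bracket is a $C^{k'}$ function on $[0,1]^r$. The first product is of the form $y^\alpha(\ln y)^p$, with exponents in a fixed index set.
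\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $Y$ be the set of pairs $(x,h)$ with $x$ in a coordinate ball and $0<h<h_0$. Put $\lambda=h^{2\theta}$, which is subanalytic.

We first check that $\bW=(W_1/m(x,h),W_0)$ is tame on $Y$. As a distribution in the variable $\xi$, it equals $\int\bW(\xi)\,\delta_\xi\,d\xi$. Substitute $\zeta=\xi/\langle\xi\rangle$, which ranges over the unit ball. The integrand is a product of the following factors.
\begin{itemize}
\item The Jacobian is a power of $1-|\zeta|^2$.
\item The map $\zeta\mapsto\delta_\xi$, extended by $0$ outside the ball, is $C^k$ with values in $\cB_N$ if $N$ is large.
\item By \eqref{W0}, $W_0$ is a smooth function of $(x,h^{1/4},h^{1/4}\xi)$ where $|h^{1/4}\xi|\le2$, and equals $1$ elsewhere.
\item By \eqref{W1}, the remaining factors are, piecewise and almost everywhere, $e^{G(\sigma)}$ and fixed powers of the bounded positive subanalytic functions $|f_j|$ and $m_j$.
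\end{itemize}
So the integral is tame by Lemma \ref{lem:int}. The change of variable $\xi=A_xw$ is a linear map $\cB_N\to\cB_{N'}$, which is $C^k$ in $x$ if $N'$ is large. Hence $\bW$ is tame.

By \eqref{scale},
\[
\Phi(W_1,W_0)=\Phi(\bW)+\kappa(W_0)\sum_ja_j\ln m_j(x,h).
\]
By Lemma \ref{lem:comp}, this function is tame outside a subanalytic set of dimension at most $2d$. For all small $h$, the fiber of that set over $h$ has measure zero. By Lemma \ref{lem:int}, $I(h)=\int\rho\,\Phi(W_1,W_0)\,d\mu$ is therefore a tame function of $h$ near $0$.

In one variable, bounded subanalytic functions are analytic in $h^{1/p}$ near $0$, for some $p$. So the terms \eqref{tame} of $I(h)$ are sums of terms $h^\eta(\ln h)^i\Psi(h^{1/p})$, with $\eta$ in a fixed index set and $\Psi\in C^k$. Taylor's formula gives an expansion in powers and logarithms with error $\bigO(h^{k/p-C})$, and $k$ is arbitrary. Since $I(h)=\bigO(|\ln h|)$, no negative power occurs. Proposition \ref{prop:local} now gives \eqref{expansion}. \qed

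\section{The first coefficients}\label{sec:coeff}

From now on $\omega$ does not depend on $\lambda$. For almost every $x$, put
\[
\cD(x,h):=\Phi(W_1/\omega(x),W_0)=\Phi(W_1,W_0)-\kappa(W_0)\ln\omega(x).
\]
For large $N$ we have $W_0=1+h\cdot(\text{odd polynomial})+\bigO(h^2)$ in $\cB_N$. The Taylor polynomials of Lemma \ref{lem:Taylor} at $(1,1)$ are invariant under $w\mapsto-w$, so their linear parts vanish on odd functions. Hence $\kappa(W_0)=1+\bigO(h^2)$, and
\begin{equation}\label{split}
\ln\cE_n(\omega)=C_1n^d+n^d\int\rho\,\cD\,d\mu+\bigO(n^{d-1}).
\end{equation}

\subsection{The surface term}

For $r\le1$, let $Z_r$ be the set of points of the chart at which some $f_j$ vanishes, or $\sigma$ is not $C^2$, or one of the inequalities $|\nabla^k\sigma|\le r^{-k}$, $|\nabla^kf_j|\le r^{-k}|f_j|$, $k=1,2$, fails. This is a subanalytic family.

\begin{lemma}\label{lem:bounds}
We have $|\cD|\le C+C|\ln(\omega(x)/m(x,h))|$. If $r\ge h$ and $B(x,r)\cap Z_r=\emptyset$, then $|\cD|\le C(h/r)^2$. Finally, $\int_B|\cD|\le Ch\,\delta^{2d-1}$ for every ball $B$ of radius $\delta\in[h,1]$.
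\end{lemma}

\begin{proof}
The first bound follows from \eqref{scale}. In the second situation, $\omega(x)\asymp m(x,h)$ and $|\nabla^k\ln\omega|\le Cr^{-k}$ on $B(x,r)$. Thus $W_1/\omega(x)-1$ is, in $\cB_N$, an odd polynomial of size $\bigO(h/r)$ plus $\bigO(h^2/r^2)$. Since $\Phi(1,1)=0$, Lemma \ref{lem:Taylor}(i) gives the second bound.

For the third bound, we first note that $Z_r$ contains no ball of radius $Tr$, if $T$ is a large constant and $Tr$ is small. Indeed, by Lemma \ref{lem:m} the conditions on $f_j$ fail only on a fraction $\bigO(T^{-1/\nu})$ of such a ball. Next, let $\sigma_i$ be a component of $\sigma$ and $e$ a direction. The set where $|\partial_e^k\sigma_i|>cr^{-k}$ meets each line parallel to $e$ in a bounded number of intervals. Each has length $\bigO(r)$, as $\sigma_i$ is bounded. Finitely many directions control $\nabla^k\sigma$, so the conditions on $\sigma$ fail only on a fraction $\bigO(1/T)$ of the ball.

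Consequently the $r$-neighborhood $Z_r'$ of $Z_r$ lies within $\bigO(r)$ of $\partial Z_r$. By Lemma \ref{A:facts}(i), $Z_r'\cap B$ is covered by $C(\delta/r)^{2d-1}$ balls of radius $r$, for $r\le2\delta$. By the first bound and \eqref{average}, $Z_h'\cap B$ contributes $\bigO(h\delta^{2d-1})$. For $r=2^ih\le\delta$, the set $(Z_{2r}'\setminus Z_r')\cap B$ contributes $\bigO((h/r)^2r\delta^{2d-1})$. The rest of $B$ contributes $\bigO((h/\delta)^2\delta^{2d})$. Summing gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
By Lemma \ref{A:facts}(ii), there is a compact subanalytic set $S$ of dimension at most $2d-2$ such that, near each point of $\Sigma\setminus S$, the following hold: $\Sigma$ is an analytic hypersurface $\{y=0\}$; each $f_j$ is a power of $y$ times a unit; and on each side $\sigma$ is analytic in $|y|^{1/p}$ and the tangential variables.

The $\delta$-neighborhood of $S$ is covered by $\bigO(\delta^{2-2d})$ balls of radius $\delta$. By Lemma \ref{lem:bounds} it contributes $\bigO(h\delta)$ to $\int\rho\cD\,d\mu$.

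Outside this neighborhood, let $x$ be at signed distance $ht$ from $\Sigma$. Lemma \ref{lem:bounds} gives $|\cD|\le C_\delta\min(t^{-2},1+|\ln|t||)$. Fix $t\ne0$ and the foot of $x$ on $\Sigma$, and let $h\to0$. After a unitary change of variables, $W_1/\omega(x)\to\fw(t+\mathrm{Re}\,w_1)/\fw(t)$ in $\cB_N$, where $\fw=\fw_{a,u}$. By Lemmas \ref{lem:Taylor} and \ref{lem:1d},
\begin{equation}\label{profile}
\cD\to\mathfrak d(t):=\big(\phi*\ln(\phi*\fw)\big)(t)-\ln\fw(t).
\end{equation}
Since $\phi$ is even and $(\ln\fw)'\to0$ at infinity, $\int_\R(\phi*\ln\fw-\ln\fw)=0$. Hence $\int_\R\mathfrak d=c(a,u)$.

By dominated convergence, and then letting $\delta\to0$, we get $h^{-1}\int\rho\cD\,d\mu\to C_2$. With \eqref{split}, this proves the formula with error $o(n^{d-1/2})$. Theorem \ref{thm:main} improves this error by a power of $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
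Put $x=ht+ih^{1/q}s$ and $\fw_s(t)=(t^2+s^{2q})^{a/2}$. Near $0$, Lemma \ref{lem:bounds} applies with $r\asymp h(t^2+s^{2q})^{1/2}$. It bounds $|\cD|$ by a constant times
\[
\min\big((t^2+s^{2q})^{-1},\,1+|\ln(t^2+s^{2q})|\big),
\]
which is integrable on $\R^2$ because $q\ge2$. The limit \eqref{profile} holds with $\fw=\fw_s$. Away from $0$ we have $\cD=\bigO(h^2)$. So \eqref{split} gives the claim with
\[
C=\frac1\pi\iint\big(\ln(\phi*\fw_s)-\phi*\ln\fw_s\big)(t)\,dt\,ds ,
\]
which is positive by Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FH}}

\begin{lemma}\label{lem:arc}
Let $d=1$, and let $\psi$ be a smooth function with compact support. Suppose that near its support $\omega=e^g\fw_{a,u}(y)$, where $g$ is smooth and $y$ is a defining function of a smooth curve. Then
\[
h^{-2}\int\psi\,\cD\,d\mu=\frac{c(a,u)}{\pi h}\int_{\{y=0\}}\psi\,dS+\mathcal C+\bigO(h|\ln h|).
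\]
If $Q,v,g,y,\psi$ depend smoothly on a parameter in a compact interval, then $\mathcal C$ is Lipschitz in this parameter and the error is uniform.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $(x_1,y)$ are coordinates and $|y|<1$ on $\mathrm{supp}\,\psi$. By Lemma \ref{lem:Taylor}(i), changing the normalized weights on $|\xi|>h^{-1/4}$, within $\cW_A$, changes $\Phi$ by $\bigO(h^\infty)$. So we may extend $g$ with compact support, extend the curve to a graph with bounded derivatives, and use the first line of \eqref{W1} for all $\xi$.

Write $(y,h)=\varrho(\cos\beta,\sin\beta)$ and $\eta=(y(x+h\xi)-y(x))/h$. Then
\[
\varrho^{-a}W_1=W_0\,e^{g(x+h\xi)}\,\fw_{a,u}(\cos\beta+\eta\sin\beta).
\]
When pairing with a test function, use $\eta$ as one of the integration variables. The first two factors are smooth in $(x,h)$ up to $h=0$, with derivatives of polynomial growth in $\xi$. The last factor is a smooth function of $\beta\in[0,\pi]$ with values in tempered distributions, since its singular point $-\cot\beta$ goes to infinity at the endpoints. So for every $k$ the pair $(\varrho^{-a}W_1,W_0)$ is $C^k$ in $(x_1,\varrho,\beta)$, with values in some $\cB_N^2$. By Lemma \ref{lem:Taylor}(ii), $\cD+\kappa(W_0)\ln\fw_{a,u}(\cos\beta)$ and $\kappa(W_0)$ are $C^k$ in these variables and in the parameter.

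We integrate over $y$ at fixed $x_1$. With $y=ht$, the region $|y|\le h$ gives $h$ times a $C^k$ function of $h$. For $\pm y\ge h$, the integrand is a $C^k$ function of $(y,h/y)$, and it is $\bigO(h^2/y^2)$ as in Lemma \ref{lem:bounds}. So it equals
\[
(h/y)^2\,\Theta(y)+(h/y)^3\,\Theta_\pm(y,h/y).
\]
Here $\Theta(y)/y^2$ is the coefficient of $h^2$ at fixed $y\ne0$. By Taylor's formula at $(1,1)$, this coefficient is a combination, with smooth coefficients, of $1$, the first and second derivatives of $\ln\omega$, and products of two first derivatives. Therefore $\Theta$ is a single smooth function across $y=0$.

The first term thus integrates to $2h\Theta(0)+\mathrm{const}\cdot h^2+\bigO(h^3)$, the logarithms from the two sides canceling. Expanding $\Theta_\pm$ to first order in its first argument, the second term integrates to $\mathrm{const}\cdot h+\mathrm{const}\cdot h^2+\bigO(h^3|\ln h|)$. The total coefficient of $h$ is identified by \eqref{profile}.
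\end{proof}

The lemma includes smooth weights, for which $a=u=0$. It remains to treat a neighborhood of a vertex, say $p=0$.

Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\psi(t)=-t\chi_0'(t)$, so that $\int\psi(t)dt/t=1$. For a small constant $r_0$ and a large constant $T$,
\[
\chi_0(|x|/r_0)=\chi_0\big(|x|/(Th)\big)+\int_{Th}^{r_0}\psi(|x|/r)\frac{dr}r .
\]
By Lemma \ref{lem:bounds}, the first term contributes $\bigO(1)$ to $h^{-2}\int\cD\,d\mu$.

In the second term, substitute $x=rx'$ and $\epsilon=h/r$. The rescaled data
\[
r^{-2}\big(Q(rx')-Q(0)-r\nabla Q(0)\cdot x'\big),\qquad v(rx'),\qquad r^{-b}\omega(rx')
\]
satisfy the hypotheses of Lemma \ref{lem:arc} locally on $1\le|x'|\le2$, with parameter $r\in[0,r_0]$. Up to a constant factor, their weights at scale $\epsilon$ agree with the original ones on $|\xi|\le\epsilon^{-1/4}$. We apply the lemma and integrate with respect to $dr/r$. This gives
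\begin{equation}\label{vertex}
h^{-2}\int\chi_0(|x|/r_0)\,\cD\,d\mu=\frac{1}{\pi h}\int_\Sigma\chi_0(|x|/r_0)\,c(a,u)\,dS+\mathcal C(0)\ln\frac1h+\bigO(1).
\end{equation}

The constant $\mathcal C(0)$ corresponds to $W_0=1$ and to the homogeneous weight $\omega_0=|x|^be^{F(0,\arg x)}$. After rescaling $\epsilon$ by a constant, we may take $Q=|z|^2$. Near a ray write $\omega_0=e^g\fw(y)$, where $y$ is the signed distance and $\fw=\fw_{a,u}$. We expand $\Phi$ by Lemma \ref{lem:Taylor}(i) around the weight without the factor $e^g$. The terms are as follows.
\begin{itemize}
\item The term of order zero in $\cD$ is $\mathfrak d(y/\epsilon)$. We have $\mathfrak d(t)=(\frac{a^2}8-\frac a4)t^{-2}+\bigO(t^{-4})$ at infinity. Hence, as a distribution and for some constant $c'$,
\[
\mathfrak d(y/\epsilon)=\epsilon\,c(a,u)\delta(y)+\epsilon^2\Big(c'\delta'(y)+\Big(\frac{a^2}8-\frac a4\Big)\mathrm{f.p.}\,y^{-2}\Big)+o(\epsilon^2).
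\]
\item In the term linear in $\nabla g$, the tangential derivative drops out by reflection symmetry. For the normal derivative, differentiate the formula of Lemma \ref{lem:1d} and use $\phi*(t\fw)=t(\phi*\fw)+\frac14(\phi*\fw)'$. This term equals
\[
\frac{\epsilon^2}4\,\partial_yg\cdot\partial_y\big(\ln\fw(y)+\mathfrak d(y/\epsilon)\big)=\frac{\epsilon^2}4\,\partial_yg\Big(a\,\mathrm{p.v.}\frac1y+u\,\delta(y)\Big)+o(\epsilon^2).
\]
\item The remaining terms are uniformly $\bigO(\epsilon^2)$. For $y\ne0$, their quotient by $\epsilon^2$ tends to its limit in the case $\fw=1$. By rotation invariance this limit is a combination of $\Delta g$ and $|\nabla g|^2$, where $\Delta$ is the Euclidean Laplacian. By Lemma \ref{lem:1d} it equals $\frac14\Delta g+\frac18|\nabla g|^2$.
\end{itemize}
The coefficient of $\epsilon^2$ in $\cD$ is therefore the distribution
\[
\frac14\Delta\ln\omega_0+\frac18\,\mathrm{f.p.}|\nabla\ln\omega_0|^2+\sum_j\Big(\frac{u_j}4\,\partial_yg\,\delta(y)+c_j\delta'(y)\Big),
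\]
where the sum is over the rays and the $c_j$ are constants.

We pair it with $\psi(|x|)\,d^2x/\pi$. The Laplacian gives zero, since $\ln\omega_0=b\ln|x|+F(0,\arg x)$ and $\psi(|x|)$ is radial and supported away from $0$. The $\delta'$ terms give zero, since $\partial_y|x|=0$ on a ray. On the $j$-th ray, $\partial_yg=|x|^{-1}\partial_\vartheta F_j$. Integrating the other two terms in polar coordinates, we get $\mathcal C(0)=2\gamma_p$.

Combining \eqref{split}, Lemma \ref{lem:arc} and \eqref{vertex}, we obtain
\[
\ln\cE_n(\omega)=C_1n+C_2\sqrt n+\sum_{p\in\mathcal V}\gamma_p\ln n+\bigO(1).
\]
By Theorem \ref{thm:main}, the bounded remainder has the form $C_3+\bigO(n^{-\delta})$. \qed

\appendix
\section{Results from subanalytic geometry}\label{app}

A subset of $\R^r$ is globally subanalytic if it is subanalytic as a subset of $\mathbb{P}^r(\R)$. A map is globally subanalytic if its graph is. These sets form an o-minimal structure. We use its basic properties freely \cite{DM}: choice of sections, dimension theory, generic analyticity, and uniform bounds on the number of components in families.

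\begin{lemma}[Preparation theorem \cite{Par,LR}; see {\cite[Section 3]{CCMRS}} for this form]\label{A:prep}
Let finitely many subanalytic functions of $(y,x)\in\R^r\times\R$ be given on a bounded subanalytic set. This set has a finite partition into graphs over subsets of $\R^r$ and cells
\[
\{(y,\vartheta(y)\pm t):\ y\in Y',\ t_-(y)<t<t_+(y)\},
\]
with subanalytic data and with $t_-\equiv0$ or $t_->0$. On each cell, each function is either zero or of the form
\[
c(y)\,t^q\,U(b(y),\tau_+,\tau_-),\qquad\tau_+=(t/t_+)^{1/p},\quad\tau_-=(t_-/t)^{1/p}.
\]
Here $p\ge1$ and $pq$ are integers, $c$ and $b$ are subanalytic, and $b$ is bounded. The function $U$ is analytic and positive near the closure of the range of $(b,\tau_+,\tau_-)$.
\end{lemma}

\begin{lemma}[Hironaka; see {\cite[Theorem 0.1 and Corollary 4.9]{BM}}]\label{A:unif}
A compact subanalytic set is the image of a compact real-analytic manifold of the same dimension under an analytic map.

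If an analytic function on a compact real-analytic manifold vanishes identically on no component, then it is locally a monomial times a unit after pull-back by a suitable analytic surjection from a compact manifold. This surjection is a local isomorphism on a dense open set.
\end{lemma}

\begin{lemma}\label{A:facts}
(i) \cite[Chapter 5]{YC} For a subanalytic family of sets of dimension at most $\ell$, the intersection of any member with a ball of radius $\delta$ is covered by $C(1+\delta/r)^\ell$ balls of radius $r$.

(ii) \cite{Paw} Let $\sigma(x',y)$ be bounded and subanalytic for $y>0$. Outside a closed subanalytic set of points $x'$ with empty interior, $\sigma$ is analytic in $(x',y^{1/p})$ near $(x',0)$, for some integer $p\ge1$.
\end{lemma}

\begin{thebibliography}{99}
\small
\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov, Berezin transform in polynomial Bergman spaces, \emph{Comm. Pure Appl. Math.} 63 (2010).
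\bibitem{BESW} C. Berthiere, B. Estienne, J.-M. St\'ephan and W. Witczak-Krempa, Full-counting statistics of corner charge fluctuations, arXiv:2211.05159.
\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).
\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung and A. Keles, Fisher--Hartwig asymptotics for non-Hermitian random matrices, arXiv:2512.09123.
\bibitem{BC} S.-S. Byun and C. Charlier, On the characteristic polynomial of the eigenvalue moduli of random normal matrices, arXiv:2205.04298.
\bibitem{BHWY} S.-S. Byun, H. Hedenmalm, A. Wennman and E. Yoo, Free energy expansion for determinantal Coulomb gases with general external potentials, arXiv:2612.34400.
\bibitem{CE} L. Charles and B. Estienne, Entanglement entropy and Berezin--Toeplitz operators, \emph{Comm. Math. Phys.} 376 (2020).
\bibitem{Ch} C. Charlier, Asymptotics of determinants with a rotation-invariant weight and discontinuities along circles, \emph{Adv. Math.} 408 (2022).
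\bibitem{CL} C. Charlier and J. Lenells, Exponential moments for disk counting statistics of random normal matrices in the critical regime, \emph{Nonlinearity} 36 (2023).
\bibitem{Christ} M. Christ, On the $\bar\partial$ equation in weighted $L^2$ norms in $\C^1$, \emph{J. Geom. Anal.} 1 (1991).
\bibitem{CCMRS} R. Cluckers, G. Comte, D. Miller, J.-P. Rolin and T. Servi, Integration of oscillatory and subanalytic functions, \emph{Duke Math. J.} 167 (2018).
\bibitem{CCRS} R. Cluckers, G. Comte, J.-P. Rolin and T. Servi, Mellin transforms of power-constructible functions, arXiv:2304.04538.
\bibitem{CM} R. Cluckers and D. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, \emph{Duke Math. J.} 156 (2011).
\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
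\bibitem{DS} A. Dea\~no and N. Simm, Characteristic polynomials of complex random matrices and Painlev\'e transcendents, \emph{Int. Math. Res. Not.} (2022).
\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher--Hartwig singularities, \emph{Ann. of Math.} 174 (2011).
\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996).
\bibitem{FL} M. Fenzl and G. Lambert, Precise deviations for disk counting statistics of invariant determinantal processes, \emph{Int. Math. Res. Not.} (2022).
\bibitem{FH} M. Fisher and R. Hartwig, Toeplitz determinants: some applications, theorems, and conjectures, \emph{Adv. Chem. Phys.} 15 (1968).
\bibitem{Hor} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{LR} J.-M. Lion and J.-P. Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, \emph{Ann. Inst. Fourier} 47 (1997); Int\'egration des fonctions sous-analytiques et volumes des sous-ensembles sous-analytiques, \emph{ibid.} 48 (1998).
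\bibitem{Mal} B. Malgrange, Int\'egrales asymptotiques et monodromie, \emph{Ann. Sci. \'Ec. Norm. Sup.} 7 (1974).
\bibitem{MMO} J. Marzo, L. Molag and J. Ortega-Cerd\`a, Universality for fluctuations of counting statistics of random normal matrices, arXiv:2508.04386.
\bibitem{Mel} R. Melrose, Calculus of conormal distributions on manifolds with corners, \emph{Int. Math. Res. Not.} (1992).
\bibitem{No1} K. Noda, Partition functions of two-dimensional Coulomb gases with circular root- and jump-type singularities, arXiv:2510.00843.
\bibitem{No2} K. Noda, Asymptotics for partition functions of random normal matrix models with singularities, arXiv:2609.25307.
\bibitem{Par} A. Parusi\'nski, Lipschitz stratification of subanalytic sets, \emph{Ann. Sci. \'Ec. Norm. Sup.} 27 (1994).
\bibitem{Paw} W. Paw{\l}ucki, Le th\'eor\`eme de Puiseux pour une application sous-analytique, \emph{Bull. Polish Acad. Sci. Math.} 32 (1984).
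\bibitem{RS} I. Rodr\'iguez and G. Sierra, Entanglement entropy of integer quantum Hall states in polygonal domains, arXiv:1007.5356.
\bibitem{Tian} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, \emph{J. Differential Geom.} 32 (1990).
\bibitem{WW} C. Webb and M. D. Wong, On the moments of the characteristic polynomial of a Ginibre random matrix, \emph{Proc. Lond. Math. Soc.} 118 (2019).
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
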